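\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, amsfonts}
\newtheorem{thm}{Theorem}
\newtheorem{lma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\R}{\mathbb R}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\def\na{\nabla}
\def\e{\varepsilon}

\begin{document}

\title[Type I Ricci flows and shrinking solitons]{Curvature estimates for Type I Ricci flows and shrinking Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that along a Type I Ricci flow of any dimension, the scalar curvature $S$ gives a pointwise bound for the curvature tensor $Rm$ and all of its derivatives. The estimate is local, and it requires neither a sign condition on the curvature nor a non-collapsing assumption. In particular, every complete ancient solution with $|Rm|\leq A/|t|$ satisfies $|\na^kRm|\leq C(n,A,k)S^{1+k/2}$. As an application, we prove that $|Rm|\leq CS$ on every complete gradient shrinking Ricci soliton with bounded curvature. This extends to all dimensions an estimate obtained by Munteanu and Wang in dimension four.
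\end{abstract}

\maketitle

\section{Introduction}

A family of Riemannian metrics $g(t)$ on an $n$ dimensional manifold $M$ is a solution to Hamilton's Ricci flow \cite{Hamilton-1982} if
\be\label{RF}
\frac{\partial g(t)}{\partial t}=-2\Ric(g(t)).
\ee
A solution defined for $t<T$ is said to be of Type I if its curvature tensor satisfies
\be\label{type I}
|Rm|\leq \frac{A}{T-t}
\ee
for some constant $A$, and it is called ancient if it exists on $(-\infty,T)$. The basic examples come from gradient shrinking Ricci solitons, that is, triples $(M,g,f)$ with
\be\label{shrinker}
\Ric+\na^2f=\frac12 g.
\ee
A complete shrinking soliton generates an ancient solution, which is of Type I exactly when $g$ has bounded curvature. Conversely, Type I singularities are modelled on such solitons \cite{Naber-2010}, \cite{EMT-2011}.

In dimension three, the Hamilton-Ivey estimate \cite{Hamilton-1995}, \cite{Ivey-1993} shows that the scalar curvature $S$ controls the whole curvature tensor. One has $|Rm|\leq C(|S|+1)$ along any flow on a closed manifold, and $|Rm|\leq CS$ on any complete ancient solution \cite{Chen-2009}. This is why $S$ can be used to measure the scale of a three dimensional singularity. The argument goes through a lower bound for the sectional curvature, and it has no counterpart for $n\geq4$, where even the Ricci curvature of a shrinking soliton may change sign \cite{FIK-2003}. Nevertheless, Munteanu-Wang proved the following:

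\begin{thm}\cite{MW-2015}\label{MW}
Let $(M^4,g,f)$ be a four dimensional complete gradient shrinking Ricci soliton with bounded scalar curvature. Then there is a constant $C$ such that
\be\label{pinching}
|Rm|\leq CS \text{ on } M.
\ee
\end{thm}

Their proof uses the fact that on a four dimensional soliton, $Rm$ is determined by $\Ric$ and $\na\Ric$ wherever $\na f\neq0$. This fails for $n\geq5$. It is natural to ask whether (\ref{pinching}) holds in every dimension for shrinking solitons with bounded curvature and, more generally, for Type I solutions.

Several partial results are known in general dimension. For a shrinking soliton with bounded curvature, (\ref{pinching}) is trivial if $\inf S>0$. If $\Ric\to0$ at infinity, it follows from the quadratic decay of $Rm$ proved by Munteanu-Wang \cite{MW-2017} and the lower bound for $S$ of Chow-Lu-Yang \cite{CLY-2011}. See \cite{LOQW-2026} and \cite{LiZhang-2026} for more recent curvature estimates on shrinking solitons. For general flows, Wang \cite{Wang-2012} and Chen-Wang \cite{ChenWang-2013} bounded $|\Ric|^2$ in terms of the product of the suprema of $|Rm|$ and $|S|$. Enders-M\"uller-Topping \cite{EMT-2011} showed that $S$ blows up at the Type I rate at each singular point of a Type I flow, and Buzano-Di Matteo \cite{BDM-2026} recently obtained a local version of this theorem. These two results concern the singular points themselves, and do not compare $|Rm|$ with $S$ at the nearby regular points. For homogeneous flows, B\"ohm-Lafuente-Simon \cite{BLS-2019} estimated $Rm$ by the scalar curvature without any volume assumption. To our knowledge, the question above has remained open in general.

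In this paper we answer it affirmatively. We write $S_+=\max\{S,0\}$, and $B_t(x,r)$ denotes a geodesic ball of $g(t)$. Our main result is the following local estimate.

\begin{thm}\label{main}
Let $(M^n,g(t))$, $t\in[T-r^2,T)$, be a complete Ricci flow with $n\geq2$, and let $x_0\in M$. Suppose that
$$|Rm|\leq \frac{A}{T-t}\ \text{ on } B_t(x_0,r)\ \text{ for all } t\in[T-r^2,T).$$
Then for each integer $k\geq0$ there is a constant $C_k$, depending only on $n$, $A$ and $k$, such that for all $t\in[T-\frac{r^2}{2},T)$,
\be\label{main ineq}
|\na^kRm|(x_0,t)\leq C_k\big(S_+(x_0,t)+r^{-2}\big)^{1+\frac k2}.
\ee
\end{thm}

\begin{remark}
The right hand side of (\ref{main ineq}) involves the scalar curvature at the single point $(x_0,t)$. The constants do not depend on any bound for the volume, the injectivity radius or the entropy.
\end{remark}

One consequence is a lower bound for $S$ near the singular set $\Sigma$ of a Type I flow. Here $\Sigma$ consists of the points which have no neighborhood on which $Rm$ stays bounded as $t\to T$. On $\Sigma$ itself, (\ref{profile}) below recovers the blow up rate found in \cite{EMT-2011}.

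\begin{cor}\label{finite time}
Let $(M^n,g(t))$, $t\in[0,T)$, be a complete Ricci flow satisfying (\ref{type I}). There is a constant $C=C(n,A)$ such that $|Rm|\leq C(S_++T^{-1})$ on $M\times[\frac T2,T)$. If $\Sigma\neq\emptyset$, then on the same set
\be\label{profile}
S_+(x,t)+\frac1T\geq\frac{C^{-1}}{d_t(x,\Sigma)^2+T-t}.
\ee
\end{cor}

The second part of the paper deals with ancient solutions, for which the error term in (\ref{main ineq}) disappears.

\begin{thm}\label{ancient}
Let $(M^n,g(t))$, $t\in(-\infty,0)$, be a complete ancient Ricci flow with $|Rm|\leq A/|t|$. Then for every $k\geq0$,
\be\label{ancient ineq}
|\na^kRm|\leq C_kS^{1+\frac k2}\ \text{ on } M\times(-\infty,0),
\ee
where $C_k=C_k(n,A)$. If the flow is not flat, then $S>0$ and there is a constant $C_*=C_*(n,A)\geq1$ such that
\be\label{Lipschitz}
|\na S^{-\frac12}|\leq C_*\quad\text{and}\quad |\partial_tS^{-1}|\leq C_*.
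\ee
\end{thm}

\begin{remark}
Perelman \cite{Perelman-2002} proved (\ref{Lipschitz}) for three dimensional $\kappa$-solutions. In our setting it implies that $\liminf_{t\to-\infty}|t|S(x,t)\geq C_*^{-1}$ for every $x$. Hence no blow down of a non-flat Type I ancient solution, based at a fixed point, is flat. For non-collapsed solutions this was shown by Cao-Zhang \cite{CaoZhang-2011}.
\end{remark}

\begin{remark}
The Type I bound on $Rm$ in Theorem \ref{ancient} cannot be replaced by a Type I bound on $\Ric$ (see Example \ref{product} in Section 2).
\end{remark}

Applying Theorem \ref{ancient} to self similar solutions, we obtain (\ref{pinching}) in all dimensions.

\begin{thm}\label{soliton}
Let $(M^n,g,f)$ be a complete non-flat gradient shrinking Ricci soliton with $|Rm|\leq A$, and let $p$ be a minimum point of $f$. There are positive constants $C_k=C_k(n,A)$ and $c=c(n,A)$ such that the following hold.
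\begin{enumerate}
\item[(i)] $|\na^kRm|\leq C_kS^{1+\frac k2}$ on $M$ for all $k\geq0$. In particular, $|Rm|\leq C_0S$.
\item[(ii)] $S(x)\geq c\,(1+d(x,p))^{-2}$ for all $x\in M$.
\item[(iii)] If $S\leq c$ outside a compact set, then $|Rm|\,d(\cdot,p)^2$ is bounded on $M$.
\end{enumerate}
\end{thm}

\begin{remark}
When $n=4$, Theorem \ref{MW} shows that a shrinking soliton has bounded curvature as soon as $S$ is bounded. We make no such claim for $n\geq5$. The boundedness of $Rm$ is a hypothesis of Theorem \ref{soliton}.
\end{remark}

The proof of Theorem \ref{main} starts from a familiar observation: a Type I ancient solution whose scalar curvature vanishes somewhere is Ricci flat, hence static, and hence flat. Arguments of this kind appear for instance in \cite{EMT-2011} and \cite{ChanZhu-2022}. The observation gives information only at the scale $\sqrt{T-t}$, whereas (\ref{main ineq}) concerns the scale $S^{-1/2}$, which can be much larger. We therefore go back to an earlier time at which the two scales are comparable, and show that the curvature is small there. We then carry this bound forward up to the singular time. Perelman's pseudolocality theorem is not available for the last step, since the flow may be collapsed. We replace it by a barrier argument which uses the Type I bound instead of a volume bound.

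Section 2 contains the notation and the cut off functions. In Section 3 we study the points where the scalar curvature is small. The barrier argument and the proof of Theorem \ref{main} are given in Section 4. Theorems \ref{ancient} and \ref{soliton} are proved in Section 5.

\section{Preliminaries and notations}

All manifolds are connected and have dimension $n\geq2$. A Ricci flow is called complete if each $g(t)$ is complete. In this case $d_t(x_0,x)$ is continuous in $(x,t)$, and the set $\{(x,t):d_t(x_0,x)\leq R,\ t\in I\}$ is compact for every compact time interval $I$. We may and do assume that $A\geq1$. We write
$$\Box:=\partial_t-\Delta,$$
and whenever the final time is $T=0$ we put $\tau:=-t$. The norm $|Rm|$ is the full tensor norm, so that $|\Ric(X,X)|\leq(n-1)|Rm|$ for unit vectors $X$.

The following hold along any Ricci flow:
\be\label{eqn of S}
\Box S=2|\Ric|^2,
\ee
\be\label{variation of Rm}
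\big|\partial_t|Rm|^2\big|\leq C(n)|Rm|\big(|\na^2\Ric|+|Rm||\Ric|\big),
\ee
\be\label{eqn of Rm}
\Box|Rm|\leq5|Rm|^2\quad\text{wherever } Rm\neq0.
\ee
Here (\ref{variation of Rm}) comes from the formula for the first variation of the curvature tensor. Inequality (\ref{eqn of Rm}) follows from Hamilton's evolution equation for $Rm$ and Kato's inequality; we take the value $5$ of the constant from \cite[Section 4]{Chan-2019}.

We shall use two known estimates. The first is due to Chen \cite[Corollary 2.3]{Chen-2009}: any complete Ricci flow on $[t_0,T)$ satisfies
\be\label{Chen}
S\geq-\frac{n}{2(t-t_0)}.
\ee
The second is Shi's local derivative estimate \cite{Shi-1989}, \cite[Section 13]{Hamilton-1995}: if $|Rm|\leq K\rho^{-2}$ on $B_t(x,\rho)$ for all $t\in[t_1-\rho^2,t_1]$, then
\be\label{Shi}
|\na^kRm|(x,t_1)\leq C(n,k,K)\rho^{-2-k}.
\ee
It is usually stated for a fixed ball. The form above follows from that one, because the moving balls all contain $B_{t_1-\rho^2}(x,e^{-nK}\rho)$.

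By an upper (lower) support of a function $u$ at a point of space-time, we mean a smooth function which is defined near the point, agrees with $u$ there, and lies above (below) $u$. The next lemma is due to Perelman \cite[Lemma 8.3]{Perelman-2002}. We recall the proof, since we need it in terms of supports.

\begin{lma}\label{distance}
Let $g(t)$ be a complete Ricci flow and $d(x,t):=d_t(x_0,x)$. Suppose that $0<\rho\leq d(x_1,t_1)$ and that $|Rm|(\cdot,t_1)\leq K$ on $B_{t_1}(x_0,\rho)$. Then $d$ has an upper support $\tilde d$ at $(x_1,t_1)$ such that, at this point,
$$|\na\tilde d|=1\quad\text{and}\quad\Box\tilde d\geq-(n-1)\big(\rho^{-1}+K\rho\big).$$
\end{lma}

\begin{proof}
Let $\gamma:[0,l]\to M$ be a unit speed minimizing geodesic of $g(t_1)$ from $x_0$ to $x_1$, and let $\lambda(s):=\min\{s/\rho,1\}$. For small $V\in T_{x_1}M$, extend $V$ to a parallel field $V(s)$ along $\gamma$. Define $\tilde d(\exp_{x_1}V,t)$ to be the $g(t)$-length of the curve $s\mapsto\exp_{\gamma(s)}(\lambda(s)V(s))$, where the exponential maps are those of $g(t_1)$. This is an upper support of $d$. By (\ref{RF}) and the first and second variation formulas, at $(x_1,t_1)$ we have $|\na\tilde d|=1$ and
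$$\Box\tilde d=-\int_0^l\Big[(n-1)(\lambda')^2+(1-\lambda^2)\Ric(\gamma',\gamma')\Big]ds.$$
The integrand vanishes for $s>\rho$, and the lemma follows.
\end{proof}

Now let $g(t)$, $t\in[-1,0)$, be a complete Ricci flow such that
\be\label{small ball}
|Rm|\leq \frac A\tau\ \text{ on } B_t(x_0,\sqrt\tau)\ \text{ for all } t\in[-1,0).
\ee
We define
\be\label{def of b}
L:=2(n-1)(A+1),\qquad b(x,t):=d_t(x_0,x)-L\sqrt\tau.
\ee
Apply Lemma \ref{distance} with $\rho=\sqrt\tau$ and $K=A/\tau$. At every point where $b\geq0$, it gives an upper support $\tilde b$ of $b$ with
\be\label{eqn of b}
|\na\tilde b|=1\quad\text{and}\quad\Box\tilde b\geq0
\ee
at that point. Fix a smooth non-increasing function $\theta:\R\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. For $\ell>0$ put
$$\chi_\ell:=\theta(b/\ell)^2.$$

\begin{lma}\label{cutoff}
Assume (\ref{small ball}). There is an absolute constant $c_0\geq4$ such that at every point, $\chi_\ell$ has a lower support $\tilde\chi\geq0$ which satisfies there
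\be\label{eqn of chi}
\Box\tilde\chi\leq c_0\ell^{-2}\quad\text{and}\quad|\na\tilde\chi|^2\leq c_0\ell^{-2}\tilde\chi.
\ee
\end{lma}

\begin{proof}
Where $b<\ell$, the function $\chi_\ell$ is locally constant. Elsewhere we take $\tilde\chi=\theta(\tilde b/\ell)^2$. By (\ref{eqn of b}) and $\theta'\leq0$,
$$\Box\tilde\chi=\frac{2\theta\theta'}{\ell}\Box\tilde b-\frac{2(\theta')^2+2\theta\theta''}{\ell^2}\leq\frac{2|\theta''|}{\ell^2},\qquad|\na\tilde\chi|^2=\frac{4(\theta')^2}{\ell^2}\tilde\chi.\qedhere$$
\end{proof}

We close this section with some examples which explain the hypotheses.

\begin{example}\label{product}
Take the product of a shrinking round sphere with a closed non-flat Ricci flat manifold. This ancient solution satisfies $|\Ric|\leq C/|t|$, and it has bounded curvature for $t\leq-1$. However, $|Rm|/S\to\infty$ as $t\to-\infty$.
\end{example}

\begin{example}
Bakas-Kong-Ni \cite{BKN-2012} constructed collapsed Type I ancient solutions on spheres. Theorem \ref{ancient} applies to them, although their blow downs have no lower bound on the injectivity radius.
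\end{example}

\begin{example}\label{thin}
A long thin flat cylinder, capped off at both ends, becomes extinct in an arbitrarily short time if it is thin enough. As Topping observed (see \cite{Lu-2010}), this shows that a curvature bound on a large ball need not persist for a definite time when the ball is collapsed. Proposition \ref{pseudolocality} below shows that a Type I bound excludes this behavior.
\end{example}

\section{Estimates at points of small scalar curvature}

We first show that if a non-negative supersolution of the heat equation is small at $x_0$ at some time, however close to the singular time, then it was already small somewhere near $x_0$ at time $-1$.

\begin{lma}\label{go back}
Let $g(t)$, $t\in[-1,0)$, be a complete Ricci flow satisfying (\ref{small ball}), and put $L_1:=L+2\sqrt{2c_0}$. Let $w\geq0$ be a smooth function on $M\times[-1,0)$ with $\Box w\geq0$. Then there is a point $y$ with $d_{-1}(x_0,y)\leq L_1$ such that
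$$w(y,-1)\leq2w(x_0,t)\ \text{ for all } t\in[-1,0).$$
\end{lma}

\begin{proof}
Let $m$ be the minimum of $w(\cdot,-1)$ on the closed ball of radius $L_1$ about $x_0$. With $\ell:=\sqrt{2c_0}$, consider
$$h:=m\Big(\chi_\ell-\frac{t+1}{2}\Big).$$
By Lemma \ref{cutoff}, $h$ has at each point a lower support $\tilde h$ with $\Box\tilde h\leq0$. On $\{b\geq2\ell\}$ we have $h\leq0\leq w$. At $t=-1$, the set $\{b\leq2\ell\}$ is the closed ball of radius $L_1$, so $h\leq w$ everywhere at that time. The maximum principle on $\{b\leq2\ell\}$ gives $w\geq h$ for all $t\in[-1,0)$. Since $\chi_\ell(x_0,t)=1$, we conclude that $w(x_0,t)\geq m/2$.
\end{proof}

The next proposition is a quantitative form of the observation made in the introduction. We do not pass to a limit of the manifolds, so the injectivity radius plays no role.

\begin{prop}\label{small curvature}
Given $n$, $A$, $\e>0$ and $\Lambda\geq1$, there exist $\delta>0$ and $D\geq\Lambda+1$ with the following property. Let $(M^n,g(t))$, $t\in[-D,-1]$, be a complete Ricci flow with $|Rm|\leq A/|t|$ on $B_t(x_0,D)$ for all $t$. Let $a$ be a constant such that $w:=S+a$ is non-negative. If $w(y,-1)\leq\delta$ at some point $y$ with $d_{-1}(x_0,y)\leq\Lambda$, then
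$$|Rm|(\cdot,-1)\leq\e\ \text{ on } B_{-1}(x_0,\Lambda).$$
\end{prop}

\begin{proof}
Suppose not. Then there are counterexamples $(M_j,g_j(t),x_j,y_j,w_j)$ with $\delta_j\to0$ and $D_j\to\infty$. Fix $H\geq2$ with $A/H\leq\e/2$, and set
$$P_j(R):=B_{-1}(x_j,R)\times[-H,-1].$$
For $t\in[-H-1,-1]$ we have $|Rm|\leq A$ on $B_t(x_j,D_j)$. As long as a curve stays in these balls, its length changes by a factor of at most $e^{nAH}$. Hence for each fixed $R$ and all large $j$, the metrics $g_j(t)$ are uniformly equivalent on $P_j(R)$, and (\ref{Shi}) gives
\be\label{derivative bounds}
|\na^kRm|\leq C(n,A,k)\ \text{ on } P_j(R).
\ee
By the evolution equations, $\partial_tw_j$ and $\partial_t^2w_j$ are also uniformly bounded there. We say that a sequence of tensors tends to zero locally if its supremum on $P_j(R)$ tends to zero for every $R$.

\smallskip
\noindent\emph{Step 1: $w_j$ tends to zero locally.} Otherwise, along a subsequence, there are $R,\mu>0$ and points $(z_j,s_j)\in P_j(R)$ with $w_j(z_j,s_j)\geq4\mu$. The first derivatives of $w_j$ are bounded. So, after decreasing $s_j$ slightly if necessary, we can find $\sigma\in(0,1)$ independent of $j$ such that
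$$-H\leq s_j\leq-1-\sigma\quad\text{and}\quad w_j(\cdot,s_j)\geq\mu\ \text{ on } B_{s_j}(z_j,\sigma).$$
For $t\in[s_j,-1]$ define
$$\Gamma(t):=\sigma^2+\frac{2(R+\Lambda)^2}{\sigma}(t-s_j),\qquad q:=1-\frac{d^2}{\Gamma},$$
where now $d=d_t(z_j,\cdot)$. Then $\sigma^2\leq\Gamma\leq\Gamma_0$ for some $\Gamma_0$ independent of $j$, and $|Rm|\leq A$ on $\{q\geq0\}$ for large $j$. Lemma \ref{distance} with $\rho=d$ yields, in the sense of upper supports,
$$\Box d^2\geq-2n-2(n-1)Ad^2\ \text{ on } \{q>0\}.$$
This also holds at $z_j$, where $d^2$ is smooth. Therefore, in the sense of lower supports, on $\{q>0\}$ we have $\Box q\leq C$ and $|\na q|^2=4(1-q)/\Gamma$, with $C$ independent of $j$. It follows that
$$\Box q^2\leq2Cq-\frac{8(1-q)}{\Gamma_0}\leq mq^2$$
for a constant $m>0$ independent of $j$, because the middle expression is negative when $q$ is small.

Thus $h:=\mu e^{-m(t-s_j)}q^2$ is a subsolution of the heat equation on $\{q>0\}$. It lies below $w_j$ at $t=s_j$ and on $\{q=0\}$. Since $\Box w_j\geq0$, the maximum principle gives $w_j\geq h$ on $\{q\geq0\}$. Finally, $d_{-1}(z_j,y_j)\leq R+\Lambda$ and $\Gamma(-1)\geq2(R+\Lambda)^2$, so $q(y_j,-1)\geq\frac12$. Hence
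$$\delta_j\geq w_j(y_j,-1)\geq\frac{\mu}{4}e^{-mH},$$
which is impossible for large $j$.

\smallskip
\noindent\emph{Step 2: $\Ric$ and $\na^2\Ric$ tend to zero locally.} Let $Z$ be a tensor and $X$ a unit vector at a point $x$. Taylor's formula along the geodesic with initial velocity $X$ gives, for every $s>0$,
$$|\na^2_{X,X}Z|(x)\leq\frac{4}{s^2}\sup_{B(x,s)}|Z|+s\sup_{B(x,s)}|\na^3Z|.$$
The antisymmetric part of $\na^2Z$ is bounded by $C|Rm||Z|$. Consequently, if $Z_j$ tends to zero locally and $\na^3Z_j$ is uniformly bounded on each $P_j(R)$, then $\na^2Z_j$ tends to zero locally.

By Step 1 and (\ref{derivative bounds}), this applies to $Z_j=w_j$. Taylor's formula in $t$ shows in the same way that $\partial_tw_j$ tends to zero locally. Since $2|\Ric|^2=\Box w_j$ by (\ref{eqn of S}), the Ricci tensors tend to zero locally. We can now take $Z_j=\Ric(g_j)$, which proves the assertion for $\na^2\Ric$.

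\smallskip
\noindent\emph{Step 3.} By Step 2 and (\ref{variation of Rm}), $\partial_t|Rm|^2$ tends to zero locally. Integrating from $-H$ to $-1$, we get
$$\sup_{B_{-1}(x_j,\Lambda)}|Rm|^2(\cdot,-1)\leq\frac{A^2}{H^2}+o(1)\leq\frac{\e^2}{4}+o(1).$$
This contradicts the choice of the sequence.
\end{proof}

\section{Proof of Theorem \ref{main}}

We now show that under a Type I bound, small curvature on a large ball gives a curvature bound up to the singular time. Local estimates of this kind were proved by Perelman \cite[Theorem 10.3]{Perelman-2002} and Lu \cite{Lu-2010} under a lower volume bound, and by Chen \cite{Chen-2009} under a curvature bound which degenerates at the initial time. Our bound degenerates at the final time. The point is that a region of large curvature can then advance only at a speed of order $\tau^{-1/2}$, which is integrable.

\begin{prop}\label{pseudolocality}
There are an absolute constant $\e_0>0$ and a constant $\Lambda_0=\Lambda_0(n,A)\geq1$ with the following property. Let $(M^n,g(t))$, $t\in[-1,0)$, be a complete Ricci flow such that
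$$|Rm|\leq\frac A\tau\ \text{ on } B_t(x_0,\Lambda_0)\ \text{ for all } t\in[-1,0),$$
and $|Rm|(\cdot,-1)\leq\e_0$ on $B_{-1}(x_0,\Lambda_0)$. Then
$$|Rm|\leq1\ \text{ on } B_t(x_0,1)\ \text{ for all } t\in[-1,0).$$
\end{prop}

\begin{proof}
Let $c_0\geq4$ be the constant in Lemma \ref{cutoff}. We set
$$\kappa:=3c_0+6,\qquad\e:=\frac{1}{\kappa+2}\leq\frac1{20},\qquad\e_0:=\frac\e2,$$
$$\eta_0:=\sqrt{8A/\e},\qquad N:=10A\eta_0,\qquad\Lambda_0:=L+N+\eta_0+3.$$
Let $b$ be the function in (\ref{def of b}). We use two barriers in succession.

\smallskip
\noindent\emph{Step 1: we have}
\be\label{rough}
\tau|Rm|<\e\ \text{ on } \{b\leq2\}.
\ee
By (\ref{eqn of Rm}), the function $u:=\tau|Rm|$ satisfies
\be\label{eqn of u}
\tau\Box u\leq(5u-1)u\quad\text{wherever } u>0.
\ee
Define
$$\zeta:=\frac{b-2}{\sqrt\tau}-N,\qquad\eta:=\max\{\zeta,0\},\qquad\phi:=\e\Big(1+\frac{\eta^2}{8}\Big),$$
and let $U:=\{\eta\leq\eta_0\}$. On $U$ we have $d_t(x_0,\cdot)\leq\Lambda_0-1$, and so $u\leq A$. We claim that $u<\phi$ on $U$. This implies (\ref{rough}), since $\eta=0$ on $\{b\leq2\}$.

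The claim holds at $t=-1$. It also holds on $\{\eta=\eta_0\}$, where $\phi=\e+A$. If it fails, there is a first time at which $u=\phi$ at some point of $U$, and $\eta<\eta_0$ at that point.

We construct an upper support $\tilde\phi$ of $\phi$ there. If $\zeta<0$, we take $\tilde\phi=\e$. If $\zeta\geq0$, then $b>0$. In this case let $\tilde\zeta$ be obtained from $\zeta$ by replacing $b$ with $\tilde b$, and take $\tilde\phi=\e(1+\tilde\zeta^2/8)$. By (\ref{eqn of b}),
$$\tau\Box\tilde\zeta=\sqrt\tau\,\Box\tilde b+\frac{b-2}{2\sqrt\tau}\geq\frac{\eta+N}{2},\qquad\tau|\na\tilde\zeta|^2=1.$$
In both cases, therefore,
$$\tau\Box\tilde\phi\geq\frac\e8\big(\eta(\eta+N)-2\big).$$
At a first point of contact, $\Box(u-\tilde\phi)\geq0$. Together with (\ref{eqn of u}) this gives
\be\label{contact}
\frac\e8\big(\eta(\eta+N)-2\big)\leq(5u-1)u.
\ee

Suppose that $\eta^2\leq8$. Then $\e\leq u\leq2\e\leq\frac1{10}$, so the right hand side of (\ref{contact}) is at most $-\e/2$. The left hand side is at least $-\e/4$, a contradiction.

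Suppose instead that $\eta^2>8$. Then $u=\phi\leq\e\eta^2/4$. Since also $u\leq A$, (\ref{contact}) gives
$$\frac{\e\eta N}{8}\leq5Au\leq\frac{5A\e\eta^2}{4}.$$
Hence $N\leq10A\eta<10A\eta_0=N$, which is again a contradiction. This proves the claim.

\smallskip
\noindent\emph{Step 2: we have}
\be\label{sharp}
|Rm|<\psi:=\frac{1}{\chi_1+\kappa\tau}\ \text{ on } \{b\leq2\}.
\ee
At $t=-1$ this holds because $\e_0<(1+\kappa)^{-1}$. On $\{b=2\}$ we have $\psi=(\kappa\tau)^{-1}>\e/\tau$, so it holds there by (\ref{rough}). If (\ref{sharp}) fails, there is a first time at which $|Rm|=\psi$ at some point with $b<2$.

Let $\tilde\chi$ be the lower support of $\chi_1$ at this point given by Lemma \ref{cutoff}. Then $\tilde\psi:=(\tilde\chi+\kappa\tau)^{-1}$ is an upper support of $\psi$. By (\ref{eqn of chi}) and $\tilde\chi\tilde\psi\leq1$,
$$\Box\tilde\psi=(\kappa-\Box\tilde\chi)\tilde\psi^2-2|\na\tilde\chi|^2\tilde\psi^3\geq(\kappa-3c_0)\tilde\psi^2=6\tilde\psi^2.$$
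On the other hand, at a first point of contact (\ref{eqn of Rm}) gives
$$\Box\tilde\psi\leq\Box|Rm|\leq5|Rm|^2=5\tilde\psi^2.$$
This contradiction proves (\ref{sharp}).

On $B_t(x_0,1)$ we have $b\leq1$ and $\chi_1=1$, so the proposition follows from (\ref{sharp}).
\end{proof}

We can now prove the main theorem. After a translation in time and a parabolic rescaling, it reads as follows.

\begin{thm*}
Let $(M^n,g(t))$, $t\in[-1,0)$, be a complete Ricci flow with $|Rm|\leq A/|t|$ on $B_t(x_0,1)$ for all $t$. Then for all $t_1\in[-\frac12,0)$ and $k\geq0$,
$$|\na^kRm|(x_0,t_1)\leq C(n,A,k)\big(S_+(x_0,t_1)+1\big)^{1+\frac k2}.$$
\end{thm*}

\begin{proof}
Let $\e_0$ and $\Lambda_0$ be as in Proposition \ref{pseudolocality}, and let $L_1$ be as in Lemma \ref{go back}. Let $\delta$ and $D$ be the constants given by Proposition \ref{small curvature} for $\e=\e_0$ and $\Lambda=\max\{\Lambda_0,L_1\}$. Set
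$$\beta:=\min\Big\{\frac\delta2,\frac1{D^2}\Big\},\qquad W:=S_+(x_0,t_1)+n,\qquad\tau_0:=\frac\beta W.$$
The constant $\beta$ depends only on $n$ and $A$. It is therefore enough to show that
\be\label{goal}
|\na^kRm|(x_0,t_1)\leq C(n,A,k)\,\tau_0^{-1-\frac k2}.
\ee
If $|t_1|\geq\tau_0$, this follows from the Type I bound and (\ref{Shi}) with $\rho^2=|t_1|$.

Assume now that $|t_1|<\tau_0$. Consider the rescaled flow
$$\hat g(t):=\tau_0^{-1}g(\tau_0t),\qquad t\in[-D,0),$$
and put $\hat t_1:=t_1/\tau_0\in(-1,0)$. In the rest of the proof, all curvatures and balls refer to $\hat g$. Since $\tau_0\leq D^{-2}$ and $D\geq2$, we have $D\sqrt{\tau_0}\leq1$ and $D\tau_0\leq\frac12$. The first inequality shows that
$$|Rm|\leq\frac{A}{|t|}\ \text{ on } B_t(x_0,D)\ \text{ for all } t\in[-D,0).$$
By (\ref{Chen}), the scalar curvature of $g$ is at least $-n$ on $M\times[-\frac12,0)$. So the second inequality shows that
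$$w:=S+n\tau_0\geq0\ \text{ on } M\times[-D,0).$$
Moreover, $\Box w\geq0$ and $w(x_0,\hat t_1)\leq\tau_0W=\beta$.

By Lemma \ref{go back}, there is a point $y$ with $d_{-1}(x_0,y)\leq L_1$ and $w(y,-1)\leq2\beta\leq\delta$. Proposition \ref{small curvature} then gives $|Rm|(\cdot,-1)\leq\e_0$ on $B_{-1}(x_0,\Lambda_0)$. By Proposition \ref{pseudolocality}, $|Rm|\leq1$ on $B_t(x_0,1)$ for all $t\in[-1,0)$. Combining this with the Type I bound on $[-2,-1]$, we obtain
$$|Rm|\leq A\ \text{ on } B_t(x_0,1)\ \text{ for all } t\in[\hat t_1-1,\hat t_1].$$
Now (\ref{Shi}) gives $|\na^kRm|(x_0,\hat t_1)\leq C(n,A,k)$, which is (\ref{goal}) after scaling back.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite time}]
We apply Theorem \ref{main} at every point with $r^2=T$. The case $k=0$ is the first assertion. Let $W:=S_++T^{-1}$. The cases $k=0,1,2$ and (\ref{eqn of S}) show that on $M\times[\frac T2,T)$,
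$$|\na S|\leq CW^{\frac32}\quad\text{and}\quad|\partial_tS|\leq CW^2.$$
Thus $W^{-1/2}$ is Lipschitz on each time slice and $W^{-1}$ is Lipschitz in $t$, with constants depending only on $n$ and $A$. In particular, $W^{-1}(\cdot,t)$ converges uniformly to a continuous function as $t\to T$.

If this limit is positive at a point $y$, then $W$, and hence $|Rm|$, stays bounded near $y$. So the limit vanishes on $\Sigma$, and $W^{-1}(y,t)\leq C(T-t)$ for $y\in\Sigma$. For any $x\in M$ we deduce that
$$W^{-\frac12}(x,t)\leq C\big(\sqrt{T-t}+d_t(x,\Sigma)\big),$$
which implies (\ref{profile}).
\end{proof}

\section{Proofs of Theorems \ref{ancient} and \ref{soliton}}

\begin{proof}[Proof of Theorem \ref{ancient}]
Letting $t_0\to-\infty$ in (\ref{Chen}), we see that $S\geq0$. Theorem \ref{main} applies with $T=0$, any $x_0$ and any $r$. Letting $r\to\infty$ in (\ref{main ineq}) gives (\ref{ancient ineq}). Together with (\ref{eqn of S}), this implies
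\be\label{derivatives of S}
|\na S|\leq CS^{\frac32}\quad\text{and}\quad|\partial_tS|\leq CS^2,
\ee
where $C=C(n,A)$.

Suppose that $S$ vanishes at some point. By (\ref{derivatives of S}) and Gronwall's inequality, it vanishes on the whole time slice, and then at all times. The flow is then flat by (\ref{ancient ineq}). Otherwise $S>0$, and (\ref{Lipschitz}) is a restatement of (\ref{derivatives of S}).
\end{proof}

We now turn to a complete gradient shrinking Ricci soliton $(M,g,f)$. After adding a constant to $f$, we have Hamilton's identity \cite{Hamilton-1995}
\be\label{Hamilton identity}
S+|\na f|^2=f.
\ee
Cao-Zhou \cite{CaoZhou-2010} proved that for any fixed point $p$, there is a constant $c_1$ such that
\be\label{growth of f}
f(x)\geq\frac14\big(d(x,p)-c_1\big)^2\quad\text{whenever } d(x,p)\geq c_1.
\ee
In particular, $f$ is proper and attains its minimum.

If $|Rm|\leq A$, then $\na^2f$ is bounded by (\ref{shrinker}), and so the vector field $\na f$ is complete. For $t<0$, let $\Phi_t$ be the diffeomorphisms defined by
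$$\partial_t\Phi_t=\frac{1}{|t|}\na f\circ\Phi_t,\qquad\Phi_{-1}=\mathrm{id}.$$
Then $g(t):=|t|\Phi_t^*g$ is a complete ancient Ricci flow with $g(-1)=g$ and $|Rm|\leq A/|t|$. Its scalar curvature is
\be\label{self similar}
S(x,t)=\frac{S(\Phi_t(x))}{|t|}.
\ee

\begin{proof}[Proof of Theorem \ref{soliton}]
Part (i) is (\ref{ancient ineq}) at $t=-1$.

For (ii), note that $\na f(p)=0$, so $\Phi_t(p)=p$. By (\ref{self similar}), $S(p,t)^{-1}=|t|/S(p)$. The second inequality in (\ref{Lipschitz}) then gives $S(p)^{-1}\leq C_*$, and the first gives
$$S(x)^{-\frac12}\leq\sqrt{C_*}+C_*\,d(x,p)\leq C_*\big(1+d(x,p)\big).$$
Hence (ii) holds with $c:=\frac12C_*^{-2}$.

For (iii), choose $F\geq2$ so large that $S\leq c$ on $\{f\geq F\}$. By (\ref{Hamilton identity}), $|\na f|\geq1$ on this set. Therefore every point $z$ with $f(z)\geq F$ has the form $z=\Phi_t(x)$ with $f(x)=F$ and $t\in[-1,0)$. Using (\ref{Hamilton identity}) and $S\geq0$, we have
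$$\frac{d}{dt}f(\Phi_t(x))\leq\frac{f(\Phi_t(x))}{|t|},$$
and so $f(z)\leq F/|t|$. On the other hand, (\ref{Lipschitz}) shows that
$$S(x,t)^{-1}\geq S(x)^{-1}-C_*\geq2C_*^2-C_*\geq1.$$
By (\ref{self similar}), it follows that
$$S(z)=|t|\,S(x,t)\leq|t|\leq\frac{F}{f(z)}.$$
Part (iii) now follows from (i) and (\ref{growth of f}).
\end{proof}

\end{document}
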